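\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools,bm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}

\begin{document}

\title[Hermitian forms over $p$-adic function fields]{Hermitian $u$-invariants of $p$-adic function fields\\ via a Chevalley-Warning argument on $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $F$ be a field of transcendence degree $n$ over $\Q_p$. We bound the dimension of an anisotropic hermitian form over a division algebra with involution over $F$, independently of the algebra and of $p$. For unitary involutions the bound is $5\cdot 2^{n-1}$, and no bound below $2^{n+1}$ is possible. We deduce this from a sharp criterion: $r$ quadratic forms over a $p$-adic field have a nontrivial common zero if, over the algebraic closure, they vanish on a subspace of dimension greater than $2r$. The criterion is proved by summing an indicator function over the torsion points of a $p$-divisible group attached to the subspace.
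\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is a prime, and $p=2$ is allowed. A $p$-adic field is a finite extension of $\Q_p$ inside a fixed algebraic closure $\Qb$. For a field $F\supseteq\Q_p$, we write $\wt F$ for a compositum of $F$ and $\Qb$. A system of quadratic forms is \textbf{isotropic} if the forms have a nontrivial common zero, and a subspace is \textbf{null} for the system if all the forms vanish on it.

\subsection{Hermitian forms over $\bm p$-adic function fields}
Let $u(F)$ be the supremum of the dimensions of the anisotropic quadratic forms over $F$. For function fields over $\Q_p$ its value is known.

\begin{theorem}[Leep \cite{Leep13}]
\label{LEEP}
If $F$ is finitely generated of transcendence degree $n$ over $\Q_p$, then $u(F)=2^{n+2}$.
\end{theorem}

The case $n=1$, $p\neq 2$ is an earlier theorem of Parimala and Suresh \cite{PS10}. Our subject is the corresponding problem for hermitian forms.

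Let $D$ be a division algebra of characteristic zero and of finite degree $m$ over its center, and let $\sigma$ be an involution of $D$. We say that $(D,\sigma)$ is a \textbf{division algebra with involution over $F$} if $F$ is the field of central elements fixed by $\sigma$. The involution is \textbf{unitary} if the center is larger than $F$, and of the \textbf{first kind} otherwise. For $\varepsilon=\pm1$, an \textbf{$\varepsilon$-hermitian form} on a finite-dimensional right $D$-space $M$ is a biadditive map $h\colon M\times M\to D$ such that
\[
h(xa,yb)=\sigma(a)h(x,y)b,\qquad h(y,x)=\varepsilon\sigma(h(x,y))
\]
for $x,y\in M$ and $a,b\in D$. It is isotropic if $h(x,x)=0$ for some $x\neq0$. The \textbf{hermitian $u$-invariant} $u(D,\sigma,\varepsilon)$ is the supremum of $\dim_D M$ over the anisotropic $\varepsilon$-hermitian forms.

The values $h(x,x)$ lie in $S\coloneqq\{a\in D\mid \sigma(a)=\varepsilon a\}$, and
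\begin{equation}
\label{TYPE}
\frac{\dim_F S}{\dim_F D}=\frac{m+\tau}{2m}
\end{equation}
for some $\tau\in\{1,0,-1\}$. These three values correspond to forms of orthogonal, unitary and symplectic \textbf{type}, respectively.

From Leep's bound for systems of quadratic forms \cite{Leep84}, Mahmoudi \cite{Mahmoudi05} obtained
\[
u(D,\sigma,\varepsilon)\leq \frac{r(r+1)}{2\dim_F D}\,u(F),\qquad r=\dim_F S.
\]
For a unitary involution over a field as in Theorem~\ref{LEEP}, the right side is $2^n(m^2+1)$. Parihar and Suresh \cite{PaS13} gave bounds for algebras of period $2$ that grow exponentially with the number of quaternion factors. For function fields of curves with $p$ odd, Wu \cite{Wu18} found exact values for algebras of period $2$. The degree of a division algebra with unitary involution is unbounded already over $\Q_p(t)$, so these results leave the following question.
\begin{itemize}
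\item[(Q)] If $F$ has transcendence degree $n$ over $\Q_p$, is $u(D,\sigma,\varepsilon)$ bounded independently of $D$? Is it $O(2^n)$, as for quadratic forms?
\end{itemize}
The proof of Theorem~\ref{LEEP} finds a zero over an extension of odd degree and then descends by Springer's theorem. Such descent is not known in general for involutions of the first kind, and it fails for unitary involutions \cite{Parimala05}.

We answer both parts of (Q) affirmatively. Let $\wt m$ be the index of $D\otimes_F\wt F$ if this algebra is simple, and put $\wt m=0$ otherwise. The second case occurs exactly when $\sigma$ is unitary and the center of $D$ embeds in $\wt F$ over $F$. In all cases $\wt m\leq m$.

\begin{theorem}
\label{MAIN}
Let $F$ be a field of transcendence degree $n$ over $\Q_p$, let $(D,\sigma)$ be a division algebra with involution over $F$, of degree $m$, and let $\varepsilon=\pm1$. Then
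\begin{equation}
\label{MAINEQ}
u(D,\sigma,\varepsilon)\leq 2^{n+1}\,\frac{m+\tau}{m}+2^{n-1}\,\frac{\wt m+\tau}{m}.
\end{equation}
In particular, $u(D,\sigma,\varepsilon)\leq 5\cdot2^{n-1}(1+\tau/m)$.
\end{theorem}

Since the left side of \eqref{MAINEQ} is an integer, we have the following consequence.

\begin{cor}
\label{UNITARY}
In Theorem~\ref{MAIN}, suppose that $\sigma$ is unitary. Then $u(D,\sigma,\varepsilon)\leq5\cdot2^{n-1}$. If moreover $2^{n-1}\wt m<m$, then $u(D,\sigma,\varepsilon)\leq2^{n+1}$.
\end{cor}

The second bound is attained in every degree, so the first is within a factor $5/4$ of the best possible.

\begin{theorem}
\label{SHARP}
Let $m,n\geq1$, and suppose that $\Q_p$ has a Galois extension with dihedral group of order $2m$. Then there is a division algebra with unitary involution $(D,\sigma)$ over $\Q_p(t_1,\dots,t_n)$, of degree $m$, such that $\wt m=0$ and $u(D,\sigma,1)=2^{n+1}$.
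\end{theorem}

The hypothesis holds if $m\mid p+1$: adjoin $p^{1/m}$ to the unramified quadratic extension of $\Q_p$. By local class field theory it also holds whenever $m$ is a power of $p$.

When $n=1$, Tsen's theorem gives $\wt m\leq1$, and Theorem~\ref{MAIN} takes the following form.

\begin{cor}
\label{CURVES}
Let $F$ be the function field of a curve over a $p$-adic field, and let $(D,\sigma)$ be a division algebra with involution over $F$, of degree $m\geq2$. Then
\[
u(D,\sigma,\varepsilon)\leq
\begin{cases}
4+6/m & \text{in orthogonal type},\\
4 & \text{in unitary type},\\
4-4/m & \text{in symplectic type}.
\end{cases}
\]
\end{cor}

For odd $p$, Wu's values in orthogonal and symplectic type are $6$ and $2$ for $m=2$, and $5$ and $3$ for $m=4$. Corollary~\ref{CURVES} recovers the last three as upper bounds and extends them to $p=2$. It also extends the bound $4$, which Wu proved for quaternion algebras with unitary involution, to algebras of any period and index.

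\begin{remark}
If $F$ were a $C_{n+2}$ field, then \eqref{MAINEQ} would hold without its second term. We do not know whether that term can always be omitted. It can for quadratic forms, by Theorem~\ref{LEEP}, so in that case our bound $5\cdot 2^n$ is weaker than the known one.
\end{remark}

\subsection{Systems of quadratic forms}
By the Chevalley-Warning theorem \cite{Chevalley35}, \cite{Warning35}, a system of $r$ quadratic forms in more than $2r$ variables over a finite field is isotropic. Over a $p$-adic field, Artin's conjecture asks for the same conclusion with more than $4r$ variables. Heath-Brown \cite{HB10} proved this when the residue field has at least $(2r)^r$ elements, and this restriction is the reason for the odd degree extension in Leep's proof. For an arbitrary $p$-adic field, Martin \cite{Martin97} showed that about $2r^2$ variables suffice.

To pass to function fields without enlarging the constant field, we need a hypothesis that is linear in $r$. Our second main result places such a hypothesis on a null subspace over $\Qb$.

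\begin{theorem}
\label{LOCAL}
Let $Q_1,\dots,Q_r$ be quadratic forms in $N$ variables over a $p$-adic field $K$. Suppose that $\Qb^N$ has a null subspace of dimension $w>2r$. Then the system is isotropic over $K$.
\end{theorem}

\begin{example}
Let $Q$ be the norm form of the quaternion division algebra over $K$, and consider the forms $Q(x_1),\dots,Q(x_r)$ on $(K^4)^r$. This system is anisotropic. Over $\Qb$ the form $Q$ has a null plane, so the system has a null subspace of dimension $2r$. Thus Theorem~\ref{LOCAL} is sharp for every $K$ and every $r$.
\end{example}

The criterion extends to function fields with the usual factor $2^n$.

\begin{theorem}
\label{FUNCTION}
Let $F$ be a field of transcendence degree $n$ over $\Q_p$, and let $Q_1,\dots,Q_r$ be quadratic forms in $N$ variables over $F$. Suppose that $\wt F^N$ has a null subspace of dimension $w>2^{n+1}r$. Then the system is isotropic over $F$.
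\end{theorem}

A general system has only small null subspaces. The system $h(x,x)=0$ attached to a hermitian form of large dimension has a null subspace of nearly half the dimension over $\wt F$, and this is how Theorem~\ref{FUNCTION} leads to Theorem~\ref{MAIN}.

\subsection{Outline of the paper}
For Theorem~\ref{LOCAL} we use the classification of Scholze and Weinstein \cite{SW13} to turn the null subspace into a $p$-divisible group. We then argue as Chevalley \cite{Chevalley35} and Ax \cite{Ax64} do over a finite field, with integrality on this group taking the place of low degree. The divisibility we need, Lemma~\ref{SUM}, is a variant of Tate's computation of the discriminant of a $p$-divisible group \cite{Tate67}. Valuations of polynomials at $p$-power roots of unity were used for a different purpose by Arsovski \cite{Arsovski24}. The passage to function fields adapts the method of Tsen and Lang \cite{Lang52}.

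The lemmas on $p$-divisible groups are in \S2. Sections 3, 4, 5 and 6 prove Theorems~\ref{LOCAL}, \ref{FUNCTION}, \ref{MAIN} and \ref{SHARP}, in that order.

\section{Sums over torsion points}

Let $C$ be the completion of $\Qb$ and let $\OO$ be its ring of integers. Fix primitive $p^a$th roots of unity $\zeta_a\in C$ with $\zeta_{a+1}^p=\zeta_a$. This identifies $\Z_p(1)$ with $\Z_p$, so we omit Tate twists.

Let $G$ be a $p$-divisible group over $\OO$, with Cartier dual $G^\vee$ and Tate module $T(G)$. The Cartier pairings
\[
e_a\colon G[p^a]\times G^\vee[p^a]\longrightarrow\mu_{p^a}
\]
are morphisms of $\OO$-schemes. They identify $T(G^\vee)$ with $\Hom(T(G),\Z_p)$ in such a way that $e_a(x,y)=\zeta_a^{y(x)}$. The Hodge-Tate sequence embeds $\operatorname{Lie}(G)\otimes_\OO C$ as a subspace $W(G)$ of $T(G)\otimes_{\Z_p}C$.

\begin{theorem}[Scholze-Weinstein {\cite[Theorem B and \S5]{SW13}}]
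\label{SW}
The functor $G\mapsto(T(G),W(G))$ is an equivalence from $p$-divisible groups over $\OO$ to pairs $(T,W)$, where $T$ is a free $\Z_p$-module of finite rank and $W$ is a $C$-subspace of $T\otimes_{\Z_p} C$. A morphism $(T,W)\to(T',W')$ is a $\Z_p$-linear map $T\to T'$ that carries $W$ into $W'$. The height of $G$ is the rank of $T(G)$, the dimension of $G$ is $\dim_C W(G)$, and $W(G^\vee)$ is the annihilator of $W(G)$.
\end{theorem}

The last assertion is the exactness of the Hodge-Tate sequence, which over $\OO$ is due to Fargues \cite{Fargues08}. We also use two basic properties of $p$-divisible groups; see \cite[Chapters I and II]{Messing72}.
\begin{itemize}
\item[(P1)] For $1\leq a\leq\ell$, multiplication by $p^{\ell-a}$ is a finite locally free surjection $G[p^\ell]\to G[p^a]$.
\item[(P2)] If $I$ is the augmentation ideal of the coordinate ring of $G[p^a]$, then $I/I^2\cong(\OO/p^a\OO)^{\dim G}$.
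\end{itemize}

For the rest of this section, $G$ has height $N$ and dimension $w$, and $T=T(G)$. Let $A_a$ be the coordinate ring of $G[p^a]$. It is a free $\OO$-module of rank $p^{aN}$. Finite group schemes over $C$ are \'etale, so $A_a\otimes_\OO C$ is the ring of all $C$-valued functions on $G[p^a](C)=T/p^aT$. We therefore regard elements of $A_a$ as functions on $T$ that are constant on the cosets of $p^aT$. Their values are integral over $\OO$, hence lie in $\OO$. On points, the map in (P1) is the reduction $T/p^\ell T\to T/p^aT$. Thus $A_a\subseteq A_\ell$, and $A_\ell$ is a finitely generated projective $A_a$-module.

\begin{lemma}
\label{SUM}
For all $a\geq 1$ and $g\in A_a$, we have
\[
\sum_{x\in T/p^aT}g(x)\in p^{aw}\OO.
\]
\end{lemma}

\begin{proof}
The coordinate ring of $G^\vee[p^a]$ is $B\coloneqq\Hom_\OO(A_a,\OO)$. Extend each $\phi\in B$ to a $C$-linear functional on $A_a\otimes_\OO C$. The value of $\phi$ at a point $y\in G^\vee[p^a](C)$ is then $\phi(\chi_y)$, where $\chi_y$ is the character $x\mapsto e_a(x,y)$.

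Let $J$ be the augmentation ideal of $B$. Since $G^\vee$ has dimension $N-w$, property (P2) shows that the zeroth Fitting ideal of the $\OO$-module $J/J^2=J\otimes_B(B/J)$ is $p^{a(N-w)}\OO$. The zeroth Fitting ideal of a finitely generated module annihilates the module, and its formation commutes with base change \cite[Tag 07ZA]{Stacks}. Applying this to the $B$-module $J$, we find $\phi\in B$ such that $\phi J=0$ and such that $\phi$ has value $p^{a(N-w)}$ at $y=0$.

At each point $y\neq0$ some element of $J$ is nonzero, so $\phi$ vanishes there. Hence
\[
\phi(\chi_y)=\begin{cases}p^{a(N-w)}&\text{if }y=0,\\0&\text{otherwise.}\end{cases}
\]
The functional $g\mapsto p^{-aw}\sum_x g(x)$ takes the same values on the characters, and the characters span $A_a\otimes_\OO C$. So this functional is $\phi$, and it maps $A_a$ into $\OO$.
\end{proof}

For $G=\mu_{p^\infty}$, Lemma~\ref{SUM} says that every power sum of the $p^a$th roots of unity is divisible by $p^a$. The next lemma replaces Chevalley's observation that a polynomial of low degree cannot be supported at a single point.

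\begin{lemma}
\label{SUPPORT}
Let $1\leq a\leq\ell$, and suppose that $f\in A_\ell$ vanishes on $T\setminus p^aT$. Then $f(0)\in p^{aw}\OO$.
\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal of $A_a$. Its elements vanish on $p^aT$, so $If=0$. Since $A_\ell$ is finitely generated and projective over $A_a$, there are finitely many $b_i\in A_\ell$ and $A_a$-linear maps $\psi_i\colon A_\ell\to A_a$ such that $b=\sum_i\psi_i(b)b_i$ for all $b\in A_\ell$.

Put $g_i=\psi_i(f)$. Then $Ig_i=0$, so $g_i$ vanishes at every nonzero point of $T/p^aT$. By Lemma~\ref{SUM},
\[
g_i(0)=\sum_{x\in T/p^aT}g_i(x)\in p^{aw}\OO.
\]
As $b_i(0)\in\OO$, we get $f(0)=\sum_ig_i(0)b_i(0)\in p^{aw}\OO$.
\end{proof}

\section{Proof of Theorem~\ref{LOCAL}, following Chevalley and Ax}

Let $W\subseteq\Qb^N$ be a null subspace of dimension $w>2r$.

We first reduce to $K=\Q_p$. Let $\beta_1,\dots,\beta_d$ be a basis of $K$ over $\Q_p$. The $dr$ forms $\Tr_{K/\Q_p}(\beta_iQ_j)$ on the $\Q_p$-space $K^N$ have the same common zeros as the $Q_j$. We have
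\[
K^N\otimes_{\Q_p}\Qb=\bigoplus_{\iota\colon K\to\Qb}\Qb^N,
\]
and on this space $\Tr_{K/\Q_p}(\beta_iQ_j)$ becomes $(x_\iota)\mapsto\sum_\iota\iota(\beta_i)Q_j^\iota(x_\iota)$, where $Q_j^\iota$ is obtained by applying $\iota$ to the coefficients. Extend each $\iota$ to an automorphism of $\Qb$. Then $\bigoplus_\iota\iota(W)$ is a null subspace for the new system, of dimension $dw>2dr$. So we may assume that $K=\Q_p$.

Put $T=\Z_p^N$ and $W_C=W\otimes_{\Qb}C$. After scaling the forms, we have $Q_j(x)=B_j(x,x)$ for symmetric bilinear forms $B_j\colon T\times T\to\Z_p$. Since $W$ is null and the characteristic is zero,
\begin{equation}
\label{NULL}
B_j(W_C,W_C)=0\quad\text{for all }1\leq j\leq r.
\end{equation}
Let $G$ be the $p$-divisible group that corresponds to $(T,W_C)$ in Theorem~\ref{SW}. It has dimension $w$, and we use the notation of \S2 for it. By \eqref{NULL}, the map $T\to\Hom(T,\Z_p)$ given by $x\mapsto B_j(\,\cdot\,,x)$ carries $W_C$ into its annihilator. By Theorem~\ref{SW}, it is induced by a homomorphism $\lambda_j\colon G\to G^\vee$ over $\OO$.

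For $\ell\geq1$, consider the morphism of $\OO$-schemes
\[
G[p^\ell]\longrightarrow\mu_{p^\ell},\qquad x\longmapsto e_\ell(x,\lambda_j(x)).
\]
The pullback of the standard coordinate on $\mu_{p^\ell}$ is the function $x\mapsto\zeta_\ell^{Q_j(x)}$, which therefore lies in $A_\ell$. Hence $A_\ell$ also contains
\[
f_\ell(x)\coloneqq\prod_{j=1}^r\,\sum_{i=0}^{p^\ell-1}\zeta_\ell^{iQ_j(x)}
=\begin{cases}p^{\ell r}&\text{if }Q_j(x)\in p^\ell\Z_p\text{ for all }1\leq j\leq r,\\0&\text{otherwise.}\end{cases}
\]

Suppose that the system is anisotropic. As $T\setminus pT$ is compact, there is an integer $c\geq0$ such that $\min_j\ord_pQ_j(x)\leq c$ for all $x\in T\setminus pT$. Let $a\geq1$ and $\ell=2a+c$. Any $x\in T\setminus p^aT$ can be written as $p^bx'$ with $0\leq b<a$ and $x'\in T\setminus pT$, and then
\[
\min_j\ord_pQ_j(x)\leq2b+c<\ell.
\]
So $f_\ell$ vanishes on $T\setminus p^aT$. Lemma~\ref{SUPPORT} gives $p^{\ell r}=f_\ell(0)\in p^{aw}\OO$, that is,
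\[
aw\leq(2a+c)r.
\]
This holds for every $a\geq1$, so $w\leq2r$, a contradiction.

\section{Proof of Theorem~\ref{FUNCTION}, following Lang}

Let $W\subseteq\wt F^N$ be a null subspace of dimension $w>2^{n+1}r$, and let $t_1,\dots,t_n$ be a transcendence basis of $F$ over $\Q_p$. The forms and a basis of $W$ involve only finitely many elements of $F$. So we may assume that $F$ is finite over $\Q_p(t_1,\dots,t_n)$.

Let $K$ be the algebraic closure of $\Q_p$ in $F$. It is a $p$-adic field, and since the characteristic is zero, $F\otimes_K\Qb$ is the field $\wt F$. Put $F_0=K(t_1,\dots,t_n)$ and $d=[F:F_0]$. Then $F\otimes_{F_0}\wt F_0=\wt F$, so a basis of $F$ over $F_0$ is also a basis of $\wt F$ over $\wt F_0$. The coordinates of the $Q_j$ in this basis are $dr$ quadratic forms on the $F_0$-space $F^N$, with the same common zeros as the $Q_j$. As an $\wt F_0$-space, $W$ is null for these forms and has dimension $dw$. So we may assume that $F=K(t_1,\dots,t_n)$.

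After clearing denominators, we may assume that the coefficients of the $Q_j$ lie in $K[t_1,\dots,t_n]$ and that $W$ has a basis $v_1,\dots,v_w$ with entries in $\Qb[t_1,\dots,t_n]$. Let $c$ bound the total degrees of all these polynomials. For $e\geq0$, let $V_e$ be the $K$-space of vectors in $K[t_1,\dots,t_n]^N$ whose entries have degree at most $e+c$.

For $x\in V_e$, each $Q_j(x)$ is a polynomial of degree at most $2e+3c$. The coefficients of these polynomials form a system of
\[
r_e\coloneqq r\binom{2e+3c+n}{n}
\]
quadratic forms on $V_e$ over $K$. The subspace
\[
\Bigl\{\,\sum_{i=1}^wg_iv_i\ \Bigm|\ g_i\in\Qb[t_1,\dots,t_n],\ \deg g_i\leq e\Bigr\}\subseteq V_e\otimes_K\Qb
\]
lies in $W$, so it is null for this system. Its dimension is $w_e\coloneqq w\binom{e+n}{n}$, because the $v_i$ are linearly independent over $\wt F$.

As $e\to\infty$, the ratio $\binom{2e+3c+n}{n}/\binom{e+n}{n}$ tends to $2^n$. Since $w>2^{n+1}r$, we have $w_e>2r_e$ for large $e$. Theorem~\ref{LOCAL} then gives a nonzero $x\in V_e$ with $Q_1(x)=\dots=Q_r(x)=0$.

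\section{Proof of Theorem~\ref{MAIN}}

\begin{lemma}[Lang \cite{Lang52}, Nagata \cite{Nagata57}]
\label{LANG}
Over a field of transcendence degree $n$ over an algebraically closed field, every system of $r$ quadratic forms in more than $2^nr$ variables is isotropic.
\end{lemma}

Lemma~\ref{LANG} applies to $\wt F$. Put $\wt D=D\otimes_F\wt F$ and $\wt S=S\otimes_F\wt F$, and extend $\sigma$ to an $\wt F$-linear involution of $\wt D$. The algebra $\wt D$ is either simple or a product of two simple algebras interchanged by $\sigma$. We define $\varepsilon$-hermitian forms on right $\wt D$-modules by the same identities as before. Put $\Delta=\dim_FD$, so that $\Delta=m^2$ if $\tau=\pm1$ and $\Delta=2m^2$ if $\tau=0$.

\begin{lemma}
\label{KERNEL}
Let $P$ be a finitely generated right $\wt D$-module with an $\varepsilon$-hermitian form $h$ such that $h(x,x)\neq0$ for all $x\neq0$. Then
\[
\dim_{\wt F}P\leq2^{n-1}\,\frac{\wt m+\tau}{m}\,\Delta.
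\]
\end{lemma}

\begin{proof}
Suppose first that $\wt D$ is not simple, so that $\wt m=\tau=0$. There is a central idempotent $e$ with $\sigma(e)=1-e$. For all $x\in P$ we have $h(xe,xe)=(1-e)h(x,x)e=0$, so $Pe=0$. Likewise $P(1-e)=0$, and thus $P=0$.

Now suppose that $\wt D$ is simple. It is a matrix algebra of size $m/\wt m$ over a division algebra of degree $\wt m$. Let $e$ be a diagonal matrix unit. Then
\begin{equation}
\label{PE}
\dim_{\wt F}Pe=\frac{\wt m}{m}\dim_{\wt F}P.
\end{equation}
On $Pe$, the quadratic map $x\mapsto h(x,x)$ takes values in $S_e\coloneqq\sigma(e)\wt Se\subseteq\wt S$ and has no nontrivial zero. By Lemma~\ref{LANG},
\begin{equation}
\label{SE}
\dim_{\wt F}Pe\leq2^n\dim_{\wt F}S_e.
\end{equation}
We compute the last dimension after extending scalars to an algebraic closure $\Omega$ of $\wt F$.

If $\tau=\pm1$, the algebra becomes $M_m(\Omega)$, the idempotent $e$ has rank $\wt m$, and $\sigma(a)=g^{-1}a^{t}g$ for a symmetric or skew-symmetric matrix $g$. The map $a\mapsto ga$ identifies $\wt S\otimes\Omega$ with $\{b\mid b^{t}=\tau b\}$. Since $g\sigma(e)ae=e^{t}(ga)e$, it identifies $S_e\otimes\Omega$ with the space of bilinear forms of the same symmetry on the image of $e$. Thus $\dim_{\wt F} S_e=\wt m(\wt m+\tau)/2$.

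If $\tau=0$, the algebra becomes $M_m(\Omega)\times M_m(\Omega)$, with $\sigma(a,b)=(b^{t},a^{t})$, and $e=(e_1,e_2)$ with both $e_i$ of rank $\wt m$. The first projection identifies $\wt S\otimes\Omega$ with $M_m(\Omega)$ and $S_e\otimes\Omega$ with $e_2^{t}M_m(\Omega)e_1$. Thus $\dim_{\wt F} S_e=\wt m^2$.

In both cases $\dim_{\wt F}S_e=\wt m(\wt m+\tau)\Delta/(2m^2)$, and the lemma follows from \eqref{PE} and \eqref{SE}.
\end{proof}

Let $h$ be an anisotropic $\varepsilon$-hermitian form on a $D$-space $M$ of dimension $k$. Extend $h$ to $\wt M=M\otimes_F\wt F$, which has dimension $k\Delta$ over $\wt F$. Choose a $\wt D$-submodule $W\subseteq\wt M$ that is maximal subject to $h(W,W)=0$, and put $w=\dim_{\wt F}W$.

The coordinates of $h(x,x)$ in an $F$-basis of $S$ form an anisotropic system of $\dim_F S$ quadratic forms on the $F$-space $M$, and $W$ is null for this system. Theorem~\ref{FUNCTION} and \eqref{TYPE} give
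\begin{equation}
\label{WBOUND}
2w\leq2^{n+2}\dim_FS=2^{n+1}\,\frac{m+\tau}{m}\,\Delta.
\end{equation}

Let $W^\perp=\{x\in\wt M\mid h(x,W)=0\}$, a submodule containing $W$. Let $\Tr\colon\wt D\to\wt F$ be the trace of the regular representation. The pairing $(a,b)\mapsto\Tr(ab)$ is nondegenerate, since $\wt D$ is semisimple of characteristic zero. If $\Tr h(x,y)=0$ for all $y\in W$, then $\Tr(h(x,y)b)=\Tr h(x,yb)=0$ for all $y\in W$ and $b\in\wt D$, so $x\in W^\perp$. Hence $W^\perp$ is defined by $w$ linear equations over $\wt F$, and $P\coloneqq W^\perp/W$ satisfies
\begin{equation}
\label{PBOUND}
\dim_{\wt F}P\geq k\Delta-2w.
\end{equation}

The form $h$ induces an $\varepsilon$-hermitian form on $P$. If $x\in W^\perp$ and $h(x,x)=0$, then $h$ vanishes identically on $W+x\wt D$, so $x\in W$ by maximality. Thus Lemma~\ref{KERNEL} applies to $P$. Together with \eqref{WBOUND} and \eqref{PBOUND}, it gives
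\[
k\Delta\leq2w+\dim_{\wt F}P\leq\Bigl(2^{n+1}\,\frac{m+\tau}{m}+2^{n-1}\,\frac{\wt m+\tau}{m}\Bigr)\Delta,
\]
which proves \eqref{MAINEQ}.

\section{Proof of Theorem~\ref{SHARP}}

Let $L/\Q_p$ be Galois of degree $2m$, with group generated by an element $s$ of order $m$ and an element $\iota\notin\langle s\rangle$ of order $2$ such that $s\iota s=\iota$. Then $\iota'\coloneqq s\iota$ also has order $2$. Let $E$ be the fixed field of $s$, a quadratic extension of $\Q_p$.

Let the Galois group act on $L[t_2,\dots,t_n]$ through the coefficients. Let $R$ be the skew polynomial ring over $L[t_2,\dots,t_n]$ in a variable $z$, with $z\alpha=s(\alpha)z$, and put $t_1=z^m$. The ring $R$ is a domain, and it is free of rank $2m^2$ over the central subring $\Q_p[t_1,\dots,t_n]$. Inverting the nonzero elements of this subring gives a division algebra $D$ of degree $m$ with center $E(t_1,\dots,t_n)$.

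Since $s\iota s=\iota$, there is an involution $\sigma$ of $D$ that acts as $\iota$ on $L$ and fixes $z,t_2,\dots,t_n$. It is unitary over $F=\Q_p(t_1,\dots,t_n)$. The center of $D$ embeds in $\wt F$, so $\wt m=0$, and Corollary~\ref{UNITARY} gives $u(D,\sigma,1)\leq2^{n+1}$.

Let $\mathrm N$ and $\mathrm N'$ be the norms from $L$ to the fixed fields $L^\iota$ and $L^{\iota'}$. By local class field theory, there are $a\in L^\iota\setminus \mathrm N(L)$ and $b\in L^{\iota'}\setminus \mathrm N'(L)$. The elements $1,a,z,bz$ are fixed by $\sigma$, so
\[
h\coloneqq\langle1,-a,z,-bz\rangle\otimes\langle1,t_2\rangle\otimes\dots\otimes\langle1,t_n\rangle
\]
is a diagonal hermitian form of dimension $2^{n+1}$. We show that it is anisotropic.

Grade $R$ by the degrees in $z,t_2,\dots,t_n$, and order the degrees lexicographically. The diagonal entries $c_\nu$ of $h$ are homogeneous, and each element of $\{0,1\}^n$ is the degree of exactly two of them. If $h$ is isotropic, then clearing central denominators gives
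\[
\sum_\nu\sigma(y_\nu)c_\nu y_\nu=0
\]
with $y_\nu\in R$ not all zero. A nonzero summand has degree $2\deg y_\nu+\deg c_\nu$. So the largest degree is attained by at most two summands, and if there are two, they have the same $\deg c_\nu$ and the same $\deg y_\nu$. Take the terms of largest degree and cancel the common powers of $z,t_2,\dots,t_n$. This leaves one of the equations
\[
\iota(\alpha)\alpha-a\,\iota(\beta)\beta=0,\qquad \iota(\alpha)s(\alpha)-b\,\iota(\beta)s(\beta)=0,
\]
with $\alpha,\beta\in L$ not both zero. The first says that $\mathrm N(\alpha)=a\mathrm N(\beta)$, and the second that $\mathrm N'(\iota(\alpha))=b\mathrm N'(\iota(\beta))$. These contradict the choice of $a$ and $b$, respectively. Hence $u(D,\sigma,1)=2^{n+1}$.

\end{document}
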